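\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cc{\mathbf c}\def\eps{\varepsilon}
\def\cI{\mathcal I}\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cE{\mathcal E}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}

\title{Near-critical six-vertex model and sine-Gordon field\\ away from the free fermion point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the six-vertex model with weights $(1,1,\cc)$, $\sqrt2<\cc\le2$, perturbed by a small staggering of the first two weights. This is the height function of the Ashkin--Teller model near its critical line. We show that if the staggering vanishes with the mesh size at a suitable rate, the height function converges to the sine-Gordon field with parameter $\beta=\pi^2/\arcsin(\cc/2)\in[2\pi,4\pi)$. This takes the sine-Gordon limit of near-critical dimers, where $\beta=4\pi$, to a continuum of interacting models. The limit is universal among even local perturbations, and it yields the continuously varying specific heat exponent of the Ashkin--Teller model. The theorem holds whenever the critical model converges to the Gaussian free field, in particular for all $\cc\in[\sqrt3,2]$. The main step is to prove that this field carries all the information transmitted across a macroscopic annulus.
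\end{abstract}

\tableofcontents

\section{Introduction; main results}

\subsection{Background and overview}

Colour the faces of $\ZZ^2$ as a chessboard. A \textbf{height function} $h$ gives even values to even faces and odd values to odd faces, and changes by $\pm1$ between faces sharing a side. The four faces around a vertex $v$ form an even diagonal and an odd diagonal, and $h$ is constant on at least one of them. We say that $v$ has type $\mathsf a$ if $h$ is constant on the even diagonal only, type $\mathsf b$ if it is constant on the odd diagonal only, and type $\mathsf c$ otherwise. The \textbf{staggered six-vertex model} gives these types the weights $e^{t_v},e^{-t_v},\cc$. In other words
\begin{equation}\label{eq:model}
\PP(h)\propto \cc^{\#\{v\text{ of type }\mathsf c\}}\exp\Big(\sum_v t_vO_v\Big),\qquad O_v=1_{\{v\text{ has type }\mathsf a\}}-1_{\{v\text{ has type }\mathsf b\}}.
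\end{equation}
For $t=0$ and $\cc\le2$ the model is critical. Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} proved that for $\cc\in[\sqrt3,2]$ its height function converges to a Gaussian free field (GFF) in the plane. Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM} then obtained the limit in domains.

This paper is about the \textbf{near-critical} regime, where $t$ tends to zero with the mesh size. Physicists predict that the limit is the \textbf{sine-Gordon field}, of formal law
\begin{equation}\label{eq:formal}
\frac1Z\exp\Big(\int\rho(z)\cos(\sqrt\beta\,\Gamma(z))\,\mathrm dz\Big)\,\PP^{\mathrm{GFF}}(\mathrm d\Gamma),
\end{equation}
where $\beta$ varies continuously with $\cc$; see \cite{KB,Luk,DG}. Here $\Gamma$ has covariance $-(2\pi)^{-1}\log|z-z'|+O(1)$.

Rigorous results on this prediction concern the free fermion point $\beta=4\pi$, where the lattice model is a dimer model. After \cite{Chhita,Mason,BHS}, Berestycki, Mason and Rey \cite{BMR} identified the limit of near-critical dimers with the sine-Gordon correlations constructed in \cite{BW,PVW}. They work with the inverse Kasteleyn matrix, which has no analogue for $\beta\ne4\pi$. Away from that point, renormalisation gives relations between exponents for weakly coupled Ising models \cite{BFM}, and exponents at $\cc=2$ were obtained in \cite{Chen}. We know of no earlier proof of \eqref{eq:formal} at $\beta\neq4\pi$ for a model with nearest-neighbour weights. Informally, our result is as follows.

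\begin{thm}\label{T:intro}
Let $\cc\in[\sqrt3,2]$, or more generally let $\cc\in(\sqrt2,2]$ satisfy Assumption \ref{A}. Set $\beta=\pi^2/\arcsin(\cc/2)$. There is a sequence $t_\delta=\delta^{2-\beta/4\pi+o(1)}$ such that, on the lattice of mesh $\delta$ and with staggering $t_\delta\rho$, the field $\pi h/\sqrt\beta$ converges in law to \eqref{eq:formal}.
\end{thm}

See Theorem \ref{T:SG} for the precise statement.

\paragraph{Heuristics.} The observable $O_v$ is invariant under $h\mapsto h+2$ and $h\mapsto-h$. It changes sign if we translate by one lattice step and add $1$ to $h$. The most relevant field with these symmetries is $\cos(\pi h)$, which suggests \eqref{eq:formal}. But $O_v$ is a microscopic quantity, and convergence of $h$ to the GFF says nothing about it. It could be correlated with degrees of freedom that the limiting field does not record. Its coupling to the cosine could also vanish.

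\paragraph{Screening.} To exclude hidden degrees of freedom we use the following observation. The joint law of what happens inside and outside an annulus is unchanged if we shift the limiting field by a function supported in the annulus. A steep shift forces a circuit of constant height, and such a circuit cuts the lattice model into two independent pieces. Hence the two sides interact only through the GFF. Passing from one scale to the next is then a Gaussian computation, whose leading eigenfunction is the cosine. A correlation inequality of Lebowitz shows that $O_v$ does couple to it.

\subsection{Setup}

An \textbf{even domain} $D$ is the region enclosed by a circuit of diagonally adjacent even faces. We set $h=0$ on the circuit and put weights on the vertices strictly inside it. We write $\mu_D$ for the resulting measure at $t=0$. Odd domains are defined in the same way, with $h=1$ on an odd circuit. We write $\mu$ for the full-plane measure at $t=0$, under which $h$ is defined up to an even constant. Set
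\[
\sigma^2=\frac1{\arcsin(\cc/2)},\qquad\beta=\pi^2\sigma^2,\qquad x=\frac\beta{4\pi}\in[\tfrac12,1).
\]

\begin{assumption}\label{A}
We have $\cc\in(\sqrt2,2]$, and the multipoint correlations of the increments of $h$ under $\mu$ converge in the scaling limit to those of $\sigma$ times the full-plane GFF.
\end{assumption}

This is the hypothesis of \cite{ADHLM}, and we make it throughout. It is a theorem for $\cc\in[\sqrt3,2]$ by \cite{DKLM}. It also holds for $\cc$ close to $\sqrt2$ by \cite{GMT}, as explained in \cite{ADHLM}. The preprint \cite{OAI} obtains the full-plane limit for all $\cc\le2$; we make no other use of it.

Let $\Omega$ be a bounded simply connected Lipschitz domain. Let $D_\delta$ be even domains such that $\delta D_\delta\to\Omega$ in the Carath\'eodory sense, with boundary within $O(\delta)$ of $\partial\Omega$. Let $\phi=\sigma\Gamma$, where $\Gamma$ is the Dirichlet GFF in $\Omega$, so that $\pi\phi=\sqrt\beta\,\Gamma$. Write $\phi_r(z)$ for its average on the circle of radius $r$ about $z$, and $\Omega_r=\{z\in\Omega:\dist(z,\partial\Omega)>\sqrt r\}$. For $\rho\in C(\RR^2)$ set
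\begin{equation}\label{eq:chaos}
\cC(\rho)=\lim_{r\to0}\int_{\Omega_r}\rho(z)\,r^{-x}\cos(\pi\phi_r(z))\,\mathrm dz .
\end{equation}
For $\beta<4\pi$ this limit exists in $L^2$ and has all exponential moments \cite{Fro,JSW}; both facts also follow from Section \ref{S:SG}. The sine-Gordon law $\mathrm{SG}_\beta(\rho)$ is the law of $\phi$ weighted by $e^{\cC(\rho)}/\EE[e^{\cC(\rho)}]$.

\subsection{Scaling limit of the height function}

Let $B_R$ be the disc of radius $R$ about the vertex $0$. Fix nested even domains $D(R)$ with boundary within bounded distance of $\partial B_R$, and put
\[
u(R)=\mu_{D(R)}[O_0].
\]

\begin{thm}\label{T:SG}
The function $u$ is positive for large $R$ and regularly varying of index $-x$. Let $t_\delta=\delta^2/u(1/\delta)$ and $\rho\in C(\RR^2)$. Consider the model \eqref{eq:model} in $D_\delta$ with $t_v=t_\delta\rho(\delta v)$. Then $h(\cdot/\delta)$, tested against finitely many functions in $C_c^\infty(\Omega)$, converges in law to $\mathrm{SG}_\beta(\rho)$. The ratio of the partition function to the critical one converges to $\EE[e^{\cC(\rho)}]$.
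\end{thm}

The form of the perturbation matters only through one number.

\begin{thm}\label{T:univ}
Let $F$ be a function of finitely many heights which is invariant under $h\mapsto h+2$ and $h\mapsto-h$. Then
\[
\ell(F)=\lim_{R\to\infty}\frac{\mu_{D(R)}[F]-\mu[F]}{u(R)}
\]
exists and is finite. Weight $\mu_{D_\delta}$ by $\exp(t_\delta\sum_z\rho(\delta z)F_z)$, where $F_z$ runs over the parity-preserving translates of $F$ supported in $D_\delta$. Then the height function converges to $\mathrm{SG}_\beta(\frac12\ell(F)\rho)$.
\end{thm}

\subsection{Consequence for the Ashkin--Teller model}

The Ashkin--Teller model has two spins $\tau,\tau'\in\{\pm1\}$ at each site. An edge $e=pq$ has weight $\exp(J(\tau_e+\tau'_e)+U\tau_e\tau'_e)$, where $\tau_e=\tau_p\tau_q$. By a duality of Wegner \cite{Weg}, recalled in Section \ref{SS:AT}, the model \eqref{eq:model} with constant $t$ corresponds to
\begin{equation}\label{eq:JU}
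e^{4J}=\frac{\cc+e^t}{\cc-e^t},\qquad e^{4U}=(\cc^2-e^{2t})e^{2t}.
\end{equation}
At $t=0$, the range $\cc\in(\sqrt2,2]$ is the critical line $\sinh2J=e^{-2U}$, $0<U\le J$. It runs from two independent Ising models (excluded) to the four-state Potts model, and varying $t$ crosses it. Let
\[
f(t)=\lim_{D\uparrow\ZZ^2}\frac1{|D|}\log\mu_D\big[e^{t\sum_vO_v}\big]
\]
along squares, where $|D|$ is the number of vertices. Up to an analytic function of $t$, this is the Ashkin--Teller free energy.

\begin{thm}\label{T:free}
Let $R(t)$ satisfy $|t|\,R(t)^2u(R(t))\to1$ as $t\to0$. Then
\[
f(t)\asymp R(t)^{-2}=|t|^{2/(2-x)+o(1)}.
\]
\end{thm}

Thus the specific heat exponent, defined by $f(t)=|t|^{2-\alpha+o(1)}$, is $\alpha=(2-2x)/(2-x)$. This is the value predicted in \cite{KB}.

\begin{remark}
We do not treat $\beta\ge4\pi$, nor the sine-Gordon limit in the whole plane. We also do not identify the slowly varying part of $u$, which is expected to be a power of a logarithm at $\cc=2$.
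\end{remark}

\section{Estimates for the critical model}

This section collects the lattice estimates that we need. It is organised as follows.
\begin{itemize}
\item We recall the known inputs.
\item We bound the number of level lines crossing an annulus.
\item We deduce a mixing inequality for arbitrary observables.
\item We show that $\mu_D$ depends continuously on $D$, in total variation, near suitable discs.
\end{itemize}
Lengths are in lattice units and exceed a suitable constant. We write $A(r,R)=B_R\setminus B_r$, and $\|\cdot\|_p$ is the norm of $L^p(\mu)$.

\subsection{Known inputs}

We use the percolation representation of \cite{Lis,GL}. Even faces with diagonal adjacency form a graph whose edges correspond to the vertices of $\ZZ^2$. Given $h$, declare an edge open at type $\mathsf a$ and closed at type $\mathsf b$. At type $\mathsf c$, open it independently with probability $1/\cc$. Let $\xi$ be the set of open edges, let $s=\cos(\pi h/2)$ on even faces, and let $\omega=(s,\xi)$. The height is constant along an open path, so we call such a path \textbf{flat}; it has a level and a sign. Let $\xi^\pm$ be the open edges of sign $\pm$. We order configurations through $(s,\xi^+,-\xi^-)$.

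The centres of the four faces around a vertex span a square. Cut it along the even diagonal if the edge is open, and along the odd one otherwise. Interpolating $h$ linearly gives a continuous function $H$, and $H^{-1}(2\ZZ)$ is the union of the open clusters. Hence a set where $H<j$ and a set where $H>j$, for $j$ even, are separated by flat paths of level $j$.

An \textbf{observable} is a function of $(h,\xi)$ invariant under $h\mapsto h+2$. It is \emph{even} if it is invariant under $h\mapsto-h$. It is \emph{supported} in a set if it depends only on the faces and edges meeting that set.

\paragraph{Markov properties \cite{GL,DKLM}.} Given that a circuit is flat, the two sides are independent up to an even constant, and the inside has the law of the corresponding even domain. Given $\omega$, the spins $\sin(\pi h/2)$ on the clusters of the dual of $\xi$ are independent and uniform. The measure $\mu$ is the limit of $\mu_D$. The law of $\omega$ under $\mu$ is invariant under $s\mapsto-s$, and the law of the height increments is invariant under all lattice symmetries.

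\paragraph{Monotonicity.} With heights prescribed on any set of faces, $h$ is positively associated and is increasing in the prescribed values \cite{DKMO}.

The configuration $\omega$ is also positively associated \cite{GL}. We need this on graphs where some vertices have prescribed spins and are wired together, so we recall the reason. The weight of $\omega$ is $2^{k(\xi)+|\xi|}(\cc-1)^{n}$, where $k(\xi)$ counts clusters and $n$ counts closed edges with equal spins. Given $s$, the sets $\xi^\pm$ are therefore independent FK--Ising configurations on $\{s=\pm1\}$. The weight of $s$ is $Z(\{s=1\})Z(\{s=-1\})$, where $Z(S)=\sum_{\tau\in\{\pm1\}^S}\prod_{e\subset S}(\cc+\tau_e)$. Since $\cc^2-1\ge1$, Griffiths' inequalities show that $\log Z$ is supermodular, and association follows.

Now condition on all edges outside a region and on the spins of their endpoints. By the above, the law inside increases if we turn a boundary spin to $+$, wire $+$ vertices, or unwire $-$ vertices. We call this the \emph{comparison principle}. In particular $\mu_D$ decreases with $D$.

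\paragraph{Crossing estimates.} By \cite[Theorem 1.4]{DKMO}, for every $k$ there is $c>0$ with the following property. In any domain containing $[-2n,2n]^2$, with $n$ large and boundary values bounded by $2$,
\begin{equation}\label{eq:RSW}
\PP\big(\text{a circuit of faces with }h\ge k\text{ surrounds }[-n,n]^2\text{ in }[-2n,2n]^2\big)\ge c .
\end{equation}
In an even domain such a circuit, with $k=3$, is surrounded by a flat circuit of sign $-$. We may glue small circuits using association and the comparison principle. So a flat path of prescribed sign crosses a given rectangle, or surrounds a given annulus, with probability bounded below. This is uniform in the scale, and in $\omega$ outside a macroscopic neighbourhood of the region. We refer to these bounds as RSW.

Let $E$ be an increasing event of $\omega$ in $B_r$, and let $D\supset B_{r'}$ with $r'>r$. Given $E$, RSW gives a circuit of sign $-$ in $A(r,r')$ with probability at least $c$. Inside the outermost such circuit the law is dominated by $\mu$. Hence, with $C=C(r'/r)$ and for every circuit $\gamma\subset B_r$,
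\begin{equation}\label{eq:flatflat}
\mu(E)\le\mu_D(E)\le C\mu(E),\qquad\mu_D(\gamma\text{ is flat})\le C\mu(\gamma\text{ is flat}).
\end{equation}

\paragraph{Scaling limit at criticality.} We use the two main theorems of \cite{ADHLM}.
\begin{itemize}
\item[(G1)] If even domains of mesh $\delta$ converge in the Carath\'eodory sense to a simply connected domain, then $h$ converges in law to $\sigma$ times its Dirichlet GFF. This holds for finitely many test measures of finite energy.
\item[(G2)] Consider simply connected domains of mesh $\delta$ and bounded diameter, with arbitrary boundary values bounded by $K$. At macroscopic distance from the boundary, the difference between $\EE[h(z)]$ and its average on a small fixed circle about $z$ tends to zero uniformly.
\end{itemize}
Conditioning on a very large flat circuit, (G1) also gives the limit under $\mu$. It is $\sigma$ times the full-plane GFF modulo $2\ZZ$, with an independent uniform additive constant.

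\subsection{Counting level lines}

For a $3w\times w$ rectangle $Q$, let $n(Q)$ be the number of clusters of $\xi\cap Q$ joining its two long sides. Let $Q^+$ be the $w$-neighbourhood of $Q$.

\begin{lemma}\label{L:n}
We have $\mu(n(Q)>k\mid\omega\text{ outside }Q^+)\le(1-c)^k$.
\end{lemma}

\begin{proof}
Say that the long sides are horizontal, and explore the crossing clusters from left to right. Suppose that we have found the leftmost crossing $\gamma$ of the $k$th cluster, of sign $+$ say. Let $Q'$ be $Q$ extended by $w/2$ at both ends, and condition on everything outside the part of $Q'$ to the right of $\gamma$. By the comparison principle, the law there dominates the restriction of the measure in $Q'$ with flat $-$ boundary. By RSW, a $+$ path then joins $\gamma$ to the right side of $Q$ with probability at least $c$. In that case there is no further cluster.
\end{proof}

\begin{corollary}\label{C:tight}
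Work under $\mu$, or under $\mu_D$ with $D\supset B_{4R}$.
\begin{enumerate}
\item[(a)] Fix $\eps>0$. The supremum of $\min_\gamma H-\max_{\gamma'}H$ over curves $\gamma,\gamma'\subset B_R$ of diameter at least $\eps R$ is bounded above by a tight family of random variables.
\item[(b)] If $\nu$ is a signed measure on $B_R$ of total mass zero, then
\[
\EE[h(\nu)^2]\le C\iint\log\frac{4R}{|p-q|\vee1}\,|\nu|(\mathrm dp)\,|\nu|(\mathrm dq).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Each even level between the two values has a cluster separating $\gamma$ from $\gamma'$. This cluster meets $B_R$ and has diameter at least $\eps R$. So it is counted by one of boundedly many variables $n(Q)$.

(b) Given $\omega$, the function $h$ is a sum over dual clusters, with independent signs. Each term takes values in $[0,2]$, vanishes outside the filled cluster, and is constant on each of its holes. Only clusters meeting $B_{R+2}$ contribute to $h(\nu)$. By Lemma \ref{L:n}, the expected number of these whose filling contains $p$ and $q$ is $O(1)$ per dyadic range of diameters between $|p-q|$ and $R$. Larger diameters contribute $O(1)$ in total.
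\end{proof}

By (b) and Assumption \ref{A}, circle averages of $h$ are asymptotically equicontinuous in $L^2$ as functions of the rescaled centre and radius. We use this freely below.

For an annulus $A$, let $\osc(A)$ be the supremum of $\min_\gamma H-\max_{\gamma'}H$ over pairs of curves crossing $A$. The next lemma is in the spirit of the arm estimates of \cite{DKLM}.

\begin{lemma}\label{L:gauss}
There are $c,m_0>0$ such that for $L\ge4$ there is a variable $N\ge\osc(A(r,Lr))$, determined by $\omega$ in $A(r/2,2Lr)$, with
\[
\mu\big(N\ge m\mid\omega\text{ outside }A(r/4,4Lr)\big)\le L^{-cm^2},\qquad m>m_0 .
\]
\end{lemma}

\begin{proof}
As $H$ is Lipschitz, $\osc\le C_1r$. Suppose that $\osc\ge m$. Then flat paths of at least $m/2-1$ different levels cross the annulus.

Fix a sub-annulus $A(\varrho,2\varrho)$ and a large constant $T$, and tile it by squares of side $w=T\varrho/m$. Each square is surrounded by four $3w\times w$ rectangles. Each flat crossing visits at least $c\varrho/w$ squares, and crosses one of the four rectangles around each of them. Hence
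\begin{equation}\label{eq:LD}
\sum_Qn(Q)\ge cm^2/T ,
\end{equation}
where the sum has at most $Cm^2/T^2$ terms. These split into boundedly many classes with disjoint sets $Q^+$. By Lemma \ref{L:n} and the inequalities of H\"older and Chebyshev, \eqref{eq:LD} has conditional probability at most $\exp(-c'm^2/T+C'm^2/T^2)$. For $T$ large this is at most $e^{-c''m^2}$. Taking $T$ and $m_0/T$ large also ensures that $w$ is large and $w/\varrho$ is small.

Choose order $\log L$ well separated sub-annuli. Let $N$ be one plus the largest integer $m\le C_1r$ for which \eqref{eq:LD} holds in all of them, or $m_0$ if that is larger. Successive conditioning and a union bound finish the proof.
\end{proof}

\subsection{A mixing inequality}

Ratio mixing fails for height increments, since a steep slope propagates across an annulus. The following is a substitute.

\begin{prop}\label{P:mix}
There are constants $L_0,C$ such that for each $r$ there is a variable $W\ge1$, determined by $\omega$ in $B_{L_0r}$, with the following properties. First, $\mu[W^4\mid\omega\text{ outside }B_{L_0r}]\le C$. Second, for all nonnegative observables $F$ supported in $B_r$ and $G$ supported outside $B_{L_0r}$,
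\[
\mu[FG]\le C\|F\|_{4/3}\,\mu[GW].
\]
\end{prop}

\begin{proof}
Let $L$ be large and $\varrho=Lr$. Reveal the configuration in $B_r$, and then the open clusters in $A(r,\varrho)$ that meet $\partial B_r$, together with their adjacent edges and faces. Call the outcome $\cI$. In the same way, reveal the outside of $B_{100L\varrho}$ and the clusters in $A(100\varrho,100L\varrho)$ that meet its boundary. Call the outcome $\cO$. Each outcome is recorded up to its own even constant.

Consider the unrevealed component containing $A(2\varrho,50\varrho)$. The heights on its inner and outer boundaries lie in intervals of minimal lengths $K_\cI$ and $K_\cO$. Every even level well inside such an interval has a flat crossing of the corresponding annulus. Indeed, otherwise the revealed clusters of that level would hide either the high or the low boundary faces from the component. So $K_\cI$ and $K_\cO$ exceed the oscillations of their annuli by at most a constant. We claim that
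\begin{equation}\label{eq:IO}
\mu(\cI\mid\cO)\le C_L\,e^{C_0(K_\cI^2+K_\cO^2)}\mu(\cI),
\end{equation}
with $C_0$ independent of $L$. The proposition follows from \eqref{eq:IO}, H\"older's inequality and Lemma \ref{L:gauss}, on choosing $L$ large in terms of $C_0$.

\emph{Step 1: aligning the intervals.} Call the intervals \emph{close} if their distance is at most $10$. Let $j$ be the first even level at least $3$ above the outer interval. Let $j'$ be the first even level at least $3$ below the inner interval. Let $\gamma$ be the outermost flat circuit of level $j$ separating the two revealed sets, and $\gamma'$ the innermost one of level $j'$. Each is determined by the increments on its own side.

If the inner interval is more than $10$ above the outer one, both circuits exist and $\gamma'$ is inside $\gamma$. Now condition only on the existence of such a nested pair and on the increments beyond the two circuits. Between them, the law is $\mu$ conditioned on both being flat. By association they have equal signs with probability at least $1/2$. By association and RSW they are then joined by a flat path with probability at least $c_L$. In that case $j=j'$ and the intervals are close. The same argument applies when the inner interval is below the outer one. Hence
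\[
\mu(\cI\mid\cO)\le C_L\,\mu(\cI,\text{close}\mid\cO).
\]

\emph{Step 2: creating flat circuits.} Condition on $\cI$, $\cO$ and a close alignment. After an even shift, all boundary heights lie in $[3,K]$, with $K\le K_\cI+K_\cO+15$. Suppose first that $K\le c\varrho$ for a small constant $c$. Cut each of $A(4\varrho,8\varrho)$ and $A(16\varrho,32\varrho)$ into $K+1$ rings. Number the first family from the inside and the second from the outside.

Suppose that the two $i$th rings contain circuits of faces with $h\le K-i$. Condition on the innermost such circuit in the first, the outermost in the second, and the heights beyond them. Use monotonicity and \eqref{eq:RSW} to glue $O(K)$ circuits of size $\varrho/K$. This shows that the next two rings contain circuits with $h\le K-i-1$ with probability at least $e^{-CK}$. The same bound holds for $i=0$.

So with probability at least $e^{-CK^2}$, both annuli contain circuits with $h<0$. Then the following event $\mathcal G$ occurs: the revealed sets are separated by a flat circuit in $B_{8\varrho}$, and by another one outside $B_{16\varrho}$. Therefore
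\[
\mu(\cI\mid\cO)\le C_Le^{CK^2}\mu(\cI,\mathcal G\mid\cO).
\]

\emph{Step 3: factorising.} On $\mathcal G$, condition on the outermost separating flat circuit. It bounds an even domain $D\supset B_{16\varrho}$. Sum over the innermost one, $\gamma\subset B_{8\varrho}$. Given that $\gamma$ is flat, the law inside it is the same under $\mu_D$ and $\mu$. So \eqref{eq:flatflat} gives $\mu(\cI,\mathcal G\mid\cO)\le C\mu(\cI)$.

It remains to treat $K>c\varrho$. With positive probability $A(C\varrho,2C\varrho)$ contains a flat circuit. For $C$ large, every possible outcome $\cI$ extends to a configuration inside this circuit. Hence $\mu(\cI)\ge e^{-C'\varrho^2}\ge e^{-C''K^2}$, and \eqref{eq:IO} is trivial.
\end{proof}

Let $T_R$ be conditional expectation given the height increments on the faces not contained in $B_R$. If $F$ is supported well inside $B_R$, then $T_RF$ is supported within distance $2$ of $\partial B_R$. It is given by the same function under $\mu$ and under any $\mu_D$ with $D\supset B_{R+2}$.

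\begin{corollary}\label{C:mix}
\begin{enumerate}
\item[(a)] If $F$ is supported in $B_r$ and $R\ge L_0r+2$, then $\|T_RF\|_4\le C\|F\|_{4/3}$.
\item[(b)] Let $F_i$ be supported in $B_{r_i}(z_i)$, where the discs $B_{2L_0r_i}(z_i)$ are disjoint and contained in an even or odd domain $D$. Then
\[
\mu_D\Big[\prod_{i=1}^N|F_i|\Big]\le C^N\prod_{i=1}^N\|F_i\|_{4/3}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows by duality. For (b), take $D$ even and write $\mu_D=\mu(\,\cdot\mid\partial D\text{ flat})$. Use Proposition \ref{P:mix} to replace each $|F_i|$ in turn by a weight $W_i$. Then remove the weights one at a time by conditioning on $\omega$. The odd case follows by translation.
\end{proof}

\subsection{Continuity in the domain}

\begin{lemma}\label{L:TV}
Fix $r<r_1<r_2$ and $\eps>0$. There is $\eta>0$ such that, for all large $R$, some interval $[r_*,r_*+\eta]\subset[r_1,r_2]$ has the following property. Any two even domains between $B_{r_*R}$ and $B_{(r_*+\eta)R}$ induce laws of the height increments in $B_{rR}$ that are within $\eps$ in total variation.
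\end{lemma}

\begin{proof}
Fix $r'\in(r,r_1)$. Let $\zeta$ be the restriction of $\omega$ to $B_{r'R}$, and let $\top$ be its maximal value. If $D\subset D'$, then $\mu_D$ is $\mu_{D'}$ conditioned on an increasing event outside $B_{r'R}$. By the comparison principle,
\begin{equation}\label{eq:MLR}
\frac{\mu_D(\zeta)}{\mu_{D'}(\zeta)}\le\frac{\mu_D(\top)}{\mu_{D'}(\top)} .
\end{equation}
The function $a(D)=-\log\mu_D(\top)$ is increasing. By \eqref{eq:flatflat}, it varies by at most $C$ between $D(r_1R)$ and $D(r_2R)$.

Remove the edges of $B_{rR}$, and let $N^\pm$ count the remaining clusters of sign $\pm$ that meet $B_{rR}$. Set
\[
b(D)=\sum_\zeta\mu_{D(r_2R)}(\zeta)\;\mu_D[N^+-N^-\mid\zeta].
\]
By the comparison principle, $b$ is increasing. Its variation is at most the expected number of clusters crossing $A(rR,r'R)$, which is bounded by Lemma \ref{L:n}.

By pigeonhole there is an interval, of length depending only on $\eps'$ and the radii, on which $a$ and $b$ both vary by at most $\eps'$. Take $D\subset D'$ in this range. By \eqref{eq:MLR} we can couple the two copies of $\zeta$ with error $\eps'$. Given a common $\zeta$, couple the rest monotonically. The partitions induced on $\partial B_{rR}$ by the outside edges agree unless $N^+$ or $N^-$ differs. Using \eqref{eq:MLR} again, this has probability at most $C(b(D')-b(D))\le C\eps'$.

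When the partitions agree, so do the dual ones, by planarity. The odd spins in $B_{rR}$ can then be chosen equal, and so can the increments. For domains that are not nested, compare both with the largest domain of the range.
\end{proof}

\section{Local observables as functions of the free field}

We now rescale the lattice to have mesh $\delta$. All limits are along subsequences. Given bounded observables $V_\delta$, we may assume that $(h,V_\delta)$ converges in law to a pair $(\phi,V)$. Further tight variables can be added by passing to a further subsequence. We write
\[
\widehat V=\EE[V\mid\phi].
\]
In general $V\neq\widehat V$. The goal of this section is to show that the difference is invisible from a distance.

\subsection{Locality}

\begin{lemma}\label{L:local}
Work under $\mu$, or in even domains as in (G1). Suppose that $V_\delta$ is supported within distance $o(1)$ of a closed set $S$. Then $\widehat V(\phi+\psi)=\widehat V(\phi)$ almost surely, for every smooth $\psi$ with compact support in the domain and disjoint from $S$. Hence $\widehat V$ is a function of the restriction of $\phi$ to any neighbourhood of $S$, taken modulo $2\ZZ$ in the case of $\mu$.
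\end{lemma}

\begin{proof}
Let $B$ be a small disc disjoint from $S$, say $B=B_{5r}$, and let $\psi$ be supported in $B_{r/2}$. Let $k$ be the least even integer such that $\{H>k\}$ does not cross $A(2r,4r)$. By Corollary \ref{C:tight}(a), with probability tending to one as $K\to\infty$, the annulus $A(r,2r)$ contains a circuit of faces with $|h-k|\le K$. Condition on the outermost such circuit and on everything outside it. By (G2), the conditional mean of $h(\Delta\psi)$ tends to zero. This variable is bounded in $L^2$ by Corollary \ref{C:tight}(b). Therefore
\begin{equation}\label{eq:harness}
\EE[\widehat V\,\phi(\Delta\psi)\,\Phi]=0
\end{equation}
for every $\Phi\in L^2$ that is measurable with respect to $\phi$ outside $\overline B$.

In the plane, fix the additive constant by requiring $\phi(f_0)\in[0,2)$, where $f_0$ is a smooth probability density. Add its support to $S$, and condition on $\phi(f_0)$. We may choose $f_0$ to avoid any given $\psi$. In both settings $\phi$ is now Gaussian, and the kernels of the Wiener chaos expansion of $\widehat V$ are
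\[
k_n(z_1,\dots,z_n)=\EE[\widehat V:\!\phi(z_1)\cdots\phi(z_n)\!:].
\]
They lie in tensor powers of the Cameron--Martin space. The variable $\phi(\Delta\psi)$ is independent of $\phi$ outside $B$. So \eqref{eq:harness} says that $k_n$ is harmonic in $z_1$ away from $S\cup\{z_2,\dots,z_n\}$. For almost every $z_2,\dots,z_n$ it belongs to $H^1_{\rm loc}$ as a function of $z_1$, and points are removable for such functions. Thus $k_n$ is harmonic in each variable off $S$. This is the claimed invariance. The last assertion follows from the Markov decomposition of the GFF.
\end{proof}

\subsection{Screening}

\begin{prop}\label{P:screen}
Under $\mu$, let $F_\delta$ and $G_\delta$ be bounded observables, supported in $B_{1+o(1)}$ and outside $B_{10}$ respectively. Then, in any joint limit, $\EE[FG]=\EE[\widehat F\widehat G]$.
\end{prop}

\begin{proof}
Assume that $|F|,|G|\le1$ and put $G'=G-\widehat G$. We must show that $\EE[FG']=0$. Fix the additive constant by $h(f_0)\in[0,2)$, with $f_0$ supported outside $B_{10}$. Let $\eps>0$.

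\emph{Step 1: choosing a ring.} Choose $\eta'\in(0,1/4)$ so small that, in any domain between $B_{4+\eta'}$ and $B_{4+2\eta'}$, the average of $\phi$ on $\partial B_4$ lies in $(-1,1)$ with probability at least $1-\eps$. On this event the increments in $B_{4+\eta'/2}$ determine the heights. By Lemma \ref{L:TV}, along a subsequence there is an interval $[r_*,r_*+\eta]\subset[4+\eta',4+2\eta']$ such that
\begin{equation}\label{eq:TVabs}
\text{even domains between $B_{r_*}$ and $B_{r_*+\eta}$ give laws of $(h,\xi)|_{B_3}$ within $4\eps$ of each other.}
\end{equation}

Let $\psi$ be a radial function supported in $A(3,6)$, with Lipschitz constant $O(1/\eta)$, such that
\[
\psi=1\text{ on }A(r_*-\eta,r_*),\qquad\psi\text{ is harmonic in }A(r_*,r_*+\eta),\qquad\psi=-1\text{ on }A(r_*+\eta,r_*+2\eta).
\]
For an even integer $M$, let $\PP_M$ be the limit law weighted by the Cameron--Martin density $\cE(\phi)$ that shifts $\phi$ by $M\psi$. Conditional laws given $\phi$ are unchanged by this weight. By Lemma \ref{L:local}, $\EE[FG'\mid\phi]=\widehat{FG}-\widehat F\widehat G$ is invariant under the shift. Hence
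\begin{equation}\label{eq:nosignal}
\EE[FG']=\EE_M[FG'].
\end{equation}

\emph{Step 2: the shift forces a flat circuit.} Let $w$ be a small multiple of $\eta$. Let $\Xi$ be the event that a flat circuit of level $0$ surrounds the origin in $A(r_*+w,r_*+\eta-w)$. We claim that $\PP_M(\Xi)\to1$ as $M\to\infty$. Here and below, the indicators of lattice events are included in the joint limit.

Let $Y$ be the largest value of $\min_\gamma H$ over circuits $\gamma$ in $A(r_*-w,r_*-w/2)$. Let $\bar h$ be the average of $h$ on $\partial B_{r_*-w}$. The observable $Y-\bar h$ is tight. Indeed, compare both terms with the level of a large flat circuit, using Corollary \ref{C:tight}(a) and (G1). Near the support of this observable, $M\psi$ is an even constant. By Lemma \ref{L:local}, its limit has the same law under $\PP_M$ as under $\PP$. But $\bar h$ is shifted by $M$. So $Y\ge M/2$ with $\PP_M$-probability tending to one.

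In the same way, $A(r_*+\eta+w/2,r_*+\eta+w)$ contains a circuit with $H\le-M/2$. There is then a flat circuit of level $0$ between these two circuits.

Suppose that it meets $B_{r_*+w}$. Then it comes within $2w$ of the high circuit. Hence one of the events
\[
E_z=\{\osc(z+A(4w,16w))\ge M/2\}
\]
occurs, where $z$ ranges over a finite subset of $\partial B_{r_*}$ that does not depend on $M$. By Lemma \ref{L:gauss}, $\PP(E_z)\le e^{-cM^2}$. By Lemma \ref{L:local}, $\PP_M(E_z)$ is also the probability of $E_z$ under the shift by $M(\psi-1)\chi$, where $\chi$ is a cutoff equal to $1$ on $B_{20w}(z)$ and supported in $B_{40w}(z)$. This shift has Dirichlet energy at most $CM^2w^2/\eta^2$. By Cauchy--Schwarz,
\[
\PP_M(E_z)\le\exp(CM^2w^2/\eta^2-cM^2/2),
\]
which tends to zero if $w/\eta$ is small. The outer edge of the ring is treated in the same way. This proves the claim.

\emph{Step 3: the circuit decouples the two sides.} On $\Xi$, explore from outside up to the outermost circuit realising $\Xi$. Let $\Lambda_\delta$ be the conditional law of $(h|_{B_{r_*+w/2}},F_\delta)$, and include this random measure in the joint limit. Given $\Lambda$ and the data outside $B_{r_*+\eta-w/2}$, the pair $(\phi|_{B_{r_*+w/2}},F)$ has law $\Lambda$. Moreover, $\Lambda$ is almost surely a limit of laws arising from even domains between $B_{r_*+w}$ and $B_{r_*+\eta}$. Every such limit has three properties.
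\begin{itemize}
\item By (G1), $\phi$ is a Dirichlet GFF in a domain between these two discs.
\item By Lemma \ref{L:local}, $\Lambda[F\mid\phi]=F_\Lambda(\phi|_{B_2})$ for some function $F_\Lambda$.
\item By \eqref{eq:TVabs}, $\Lambda|F_\Lambda-F_0|\le C\eps$, where $F_0$ is the function attached to one fixed such limit.
\end{itemize}

Since $\psi$ is harmonic in the ring, $\cE=\cE_{\rm in}\cE_{\rm out}$. Here $\cE_{\rm out}$ depends only on the outside data, as does $G'$. The factor $\cE_{\rm in}$ is the exponential of a linear functional of $\phi$ in $\overline{A(3,r_*)}$. So under $\PP_M$ the conditional law inside is $\Lambda$ weighted by $\cE_{\rm in}$. This leaves $F_\Lambda$ unchanged, and shifts $\phi$ by a function $g$ that is harmonic in $B_3$.

The law of $\phi|_{B_3}$ is the same under $\PP_M$ and $\PP$. Let $\tilde\phi$ be the convolution of $\phi$ with a radial mollifier of radius $1/4$, whose conditional mean in $B_{5/2}$ is $g$. By the symmetry of centred Gaussians,
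\[
\PP_M\Big(\Xi,\ \sup_{B_{5/2}}|g|>K\Big)\le2\,\PP\Big(\sup_{B_{5/2}}|\tilde\phi|>K\Big)=:p(K).
\]
Note that $p(K)\to0$, and that $p$ does not depend on $\eps$ or $M$. When $|g|\le K$ on $B_{5/2}$, the shifted law of $\phi|_{B_2}$ has a density with second moment at most $C_K$. By Cauchy--Schwarz,
\[
\big|\EE_M[(F-F_0(\phi))G']\big|\le4\,\PP_M(\Xi^c)+4p(K)+C_K\sqrt\eps .
\]
Finally $\EE_M[F_0(\phi)G']=0$, because $\EE[G'\mid\phi]=0$. Use \eqref{eq:nosignal}, and let $M\to\infty$, $\eps\to0$ and $K\to\infty$ in this order.
\end{proof}

\section{Scaling limit of the staggering observable}

We return to lattice units. Let $h_R$ be the average of $h$ on $\partial B_R$. The goal of this section is the following result.

\begin{prop}\label{P:cos}
The function $u$ is eventually positive and is regularly varying of index $-x$. For $F$ as in Theorem \ref{T:univ}, the limit $\ell(F)$ exists and is finite, and
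\[
\big\|T_RF-\mu[F]-\ell(F)\,u(R)\cos(\pi h_R)\big\|_2=o(u(R)).
\]
Moreover $\mu[O_0]=0$ and $\ell(O_0)=1$.
\end{prop}

\subsection{From one scale to the next}

Put $V_R=\sqrt2\cos(\pi h_R)$, so that $\|V_R\|_2\to1$ and $\mu[V_R]\to0$. Let $L_1=\max(2L_0,20)$.

\begin{lemma}\label{L:step}
Let $F$ be an even observable supported in $B_{R+2}$, with $\mu[F]=0$ and $\|F\|_2\le1$. Put $a=\mu[FV_R]$ and $a'=\mu[FV_{LR}]$. As $R\to\infty$, uniformly in $F$ and in $L\in[L_1,L_1^2]$,
\[
a'=L^{-x}a+o(1),\qquad\|T_{LR}F-a'V_{LR}\|_2\le L^{-1}\|F-aV_R\|_2+o(1).
\]
\end{lemma}

\begin{proof}
Take any sequence with $R\to\infty$ and $L$ convergent, and rescale by $1/R$. Pass to a joint limit $(\phi,F,G)$ of $(h,F,T_{LR}F)$. By Corollary \ref{C:mix}(a), $T_{LR}F$ is bounded in $L^4$, so its second moment and its correlation with $F$ converge. We obtain $\EE[FG]=\EE[G^2]$. We also have $\EE[F\Phi]=\EE[G\Phi]$ for every $\Phi\in L^2$ measurable with respect to $\phi$ outside $B_L$.

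By Lemma \ref{L:local}, $\widehat G$ is such a $\Phi$, and $\widehat F$ is measurable with respect to $\phi$ in $\overline B_1$. Here we use that the $\sigma$-algebras of the GFF are continuous in the radius. By truncation, Proposition \ref{P:screen} applies to $F$ and $G$. Hence
\[
\EE[G^2]=\EE[FG]=\EE[F\widehat G]=\EE[G\widehat G]=\EE[\widehat G^2].
\]
So $G=\widehat G$, and therefore $G=\EE[\widehat F\mid\phi\text{ outside }B_L]$.

It remains to do a Gaussian computation. As a function of $\log r$, the restriction of $\phi$ to $\partial B_r$, modulo $2\ZZ$, is a stationary reversible Markov process. Its average is a Brownian motion on $\RR/2\ZZ$ with variance $\sigma^2/2\pi$ per unit time. Its other Fourier modes are independent Ornstein--Uhlenbeck processes with rates $1,2,\dots$. The function $e^{ik\pi\phi_r}$ thus decays at rate $k^2\pi\sigma^2/4=k^2x$.

Since $\frac12\le x<1$, the only rates below $1$ are $0$, for constants, and $x$, for $\cos(\pi\phi_r)$ and $\sin(\pi\phi_r)$. The variable $\widehat F$ is even and centred, so it is orthogonal to the constants and to the sine. Both estimates follow, using the inequalities of Jensen and Fatou for the norm on the right.
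\end{proof}

\begin{lemma}\label{L:dich}
Let $F$ be an even observable of bounded support with $\mu[F]=0$, and put $a_F(R)=\mu[FV_R]$. Then one of the following holds.
\begin{enumerate}
\item[(I)] The sign of $a_F$ is eventually constant, $|a_F|$ is regularly varying of index $-x$, and $\|T_RF-a_F(R)V_R\|_2=o(|a_F(R)|)$.
\item[(II)] $\|T_RF\|_2\le R^{-1+o(1)}$.
\end{enumerate}
Case (I) holds for $F=V_{R_0}-\mu[V_{R_0}]$ if $R_0$ is large.
\end{lemma}

\begin{proof}
Take $R_j=L_1^jR_0$, $a_j=a_F(R_j)$ and $b_j=\|T_{R_j}F-a_jV_{R_j}\|_2$. Applying Lemma \ref{L:step} to $T_{R_j}F$ gives
\[
a_{j+1}=L_1^{-x}a_j+o(|a_j|+b_j),\qquad b_{j+1}\le L_1^{-1}b_j+o(|a_j|+b_j).
\]
The errors are uniform in $F$, and tend to zero as $R_j\to\infty$.

Fix $\theta>0$. Suppose that $b_j<|a_j|/\theta$ for some $j$ with $R_j$ large in terms of $\theta$. Then the ratio $q=b/|a|$ satisfies $q_{j+1}\le L_1^{x-1}q_j+o(1)$, and this persists at all later steps. So $q_j\to0$ and $a_{j+1}/a_j\to L_1^{-x}$. The uniformity in $L$ in Lemma \ref{L:step} extends this to all radii, which gives (I). This case applies to $V_{R_0}-\mu[V_{R_0}]$, for which $a_0\to1$ and $b_0\to0$ as $R_0\to\infty$.

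If this happens for no $\theta$, then $a_j=o(b_j)$ and $b_{j+1}\le(L_1^{-1}+o(1))b_j$. As $\|T_RF\|_2$ decreases with $R$, we obtain (II).
\end{proof}

Let $D'(R)$ be an odd domain just inside $D(R)$, and put $d_R(F)=\mu_{D(R)}[F]-\mu_{D'(R)}[F]$. Let $L=4L_0$. By the Markov property and Corollary \ref{C:mix}(b),
\begin{equation}\label{eq:dR}
|d_{LR}(F)|\le C\|T_RF\|_2 .
\end{equation}
By (G1), the mean of $V_R$ tends to $\sqrt2L^{-x}$ in $D(LR)$, and to $-\sqrt2L^{-x}$ in $D'(LR)$. So in case (I), Corollary \ref{C:mix}(b) also gives
\begin{equation}\label{eq:flatmean}
\mu_{D(R)}[F]\sim\sqrt2\,a_F(R),\qquad d_R(F)\sim2\sqrt2\,a_F(R).
\end{equation}

\subsection{The staggering couples to the cosine (proof of Proposition \ref{P:cos})}\label{SS:AT}

Give the three types arbitrary weights $a_e,b_e,c_e$, indexed by the edges $e$ of the even lattice. Fix $s$. The domain walls of the odd spins form an even subgraph of the even lattice, so the sum over them is the high-temperature expansion of an Ising spin $\tau$. Put $\tau'=s\tau$. Up to a factor independent of the weights, the partition function becomes
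\begin{equation}\label{eq:AT}
\sum_{\tau,\tau'}\prod_e\Big(c_e\frac{1+\tau_e\tau'_e}2+a_e\frac{\tau_e+\tau'_e}2+b_e\frac{1-\tau_e\tau'_e}2\Big).
\end{equation}
An even domain gives plus boundary conditions, and an odd domain gives free boundary conditions. For the weights $(e^t,e^{-t},\cc)$ this is \eqref{eq:JU}, and $J,U>0$ for small $t$.

We now differentiate \eqref{eq:AT} in the weights at $t=0$. Any function of finitely many vertex types then has the same mean as a fixed polynomial in the variables $\tau_e,\tau'_e$, under both boundary conditions. This covers every $F$ in Theorem \ref{T:univ}, because the types in a box determine $h$ up to $h\mapsto\pm h+2k$. For $O_v$, with $e$ the edge through $v$, the polynomial is
\begin{equation}\label{eq:Opoly}
\text{const}+\frac{\cc}{2(\cc^2-1)}(\tau_e+\tau'_e)+\frac{\cc^2-2}{2(\cc^2-1)}\tau_e\tau'_e .
\end{equation}
Both coefficients are positive.

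Write $\langle\cdot\rangle^+$ and $\langle\cdot\rangle^{\rm f}$ for the spin measures attached to $D(R)$ and $D'(R)$. The couplings of the first dominate those of the second. For spin monomials $P,Q$, the inequality of Lebowitz \cite{Leb} therefore gives
\[
\langle P\rangle^+-\langle P\rangle^{\rm f}\ge\big|\langle PQ\rangle^+\langle Q\rangle^{\rm f}-\langle PQ\rangle^{\rm f}\langle Q\rangle^+\big| .
\]
With $d_R(P)=\langle P\rangle^+-\langle P\rangle^{\rm f}\ge0$, this implies $\langle Q\rangle^{\rm f}\,d_R(PQ)\le d_R(P)+d_R(Q)$. Take $Q=\tau_e$ or $Q=\tau'_e$, so that $\langle Q\rangle^{\rm f}\ge\tanh J$. By induction on the degree, and by \eqref{eq:Opoly},
\begin{equation}\label{eq:dominate}
|d_R(F)|\le C_F\sum_{v\in S_F}d_R(O_v),\qquad d_R(O_v)\ge0 ,
\end{equation}
where $S_F$ is a finite set depending only on $F$.

A unit translation changes the sign of $O_v$, so $\mu[O_v]=0$. All the $O_v$ are images of $O_0$ under parity-preserving lattice symmetries. By nesting of discs, $\|T_RO_v\|_2\le\|T_{R-|v|}O_0\|_2$.

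Suppose that $O_0$ is in case (II). By \eqref{eq:dR} and \eqref{eq:dominate}, $|d_R(F)|\le R^{-1+o(1)}$ for every $F$. This contradicts \eqref{eq:flatmean} for $F=V_{R_0}-\mu[V_{R_0}]$, since $x<1$. So $O_0$ is in case (I), and $u\sim\sqrt2\,a_{O_0}$. This is eventually positive by \eqref{eq:flatmean} and \eqref{eq:dominate}.

Now let $F$ be centred. In case (II) we have $\ell(F)=0$ by Corollary \ref{C:mix}(b), and we are done. In case (I), the ratio $a_F/a_{O_0}$ is bounded by \eqref{eq:dR}, \eqref{eq:flatmean} and \eqref{eq:dominate}. Apply Lemma \ref{L:dich} to $F-\lambda O_0$ for each real $\lambda$. It shows that $a_F/a_{O_0}-\lambda$ either tends to zero or has eventually constant sign. So the ratio converges, and by \eqref{eq:flatmean} its limit is $\ell(F)$. The $L^2$ estimate is then statement (I). \qed

\section{Identification with the sine-Gordon model}\label{S:SG}

The near-critical law is $\mu_{D_\delta}$ weighted by $e^{X_\delta}$, where
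\[
X_\delta=t_\delta\sum_v\rho(\delta v)O_v .
\]
We show that $e^{X_\delta}$ is uniformly integrable and that $(h,X_\delta)\to(\phi,\cC(\rho))$. This general scheme was used for percolation and for the Ising model in a field in \cite{GPS,CGN}.

Let $T^v_R$ be the conditional expectation $T_R$ centred at $v$. Fix $a\in(x,1)$. By Proposition \ref{P:cos} and Potter's bounds for regularly varying functions,
\begin{equation}\label{eq:potter}
\|T^v_RO_v\|_2\le C\,u(1/\delta)\,(\delta R)^{-a},\qquad1\le R\le C/\delta .
\end{equation}

\subsection{Exponential moments}

\begin{lemma}\label{L:mom}
For every $N\ge1$, $|\mu_{D_\delta}[X_\delta^N]|\le(CN^{a/2})^N$. In particular $\sup_\delta\mu_{D_\delta}[e^{\lambda X_\delta}]<\infty$ for every $\lambda\in\RR$.
\end{lemma}

\begin{proof}
Take vertices $v_1,\dots,v_N$ and put $z_i=\delta v_i$. Let $r_i$ be the distance from $z_i$ to the other points and to the boundary, or $\delta$ if that is larger. By the Markov property we may replace $O_{v_i}$ by $T^{v_i}_{R_i}O_{v_i}$, where $R_i=r_i/(10L_0\delta)$. If $R_i$ is below a constant we use $|O_{v_i}|\le1$ instead. Corollary \ref{C:mix}(b) and \eqref{eq:potter} give
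\begin{equation}\label{eq:onsager}
\Big|\mu_{D_\delta}\Big[\prod_iO_{v_i}\Big]\Big|\le\big(Cu(1/\delta)\big)^N\prod_ir_i^{-a}.
\end{equation}
This is a lattice form of Onsager's inequality, and we sum it as in \cite{JSW}. Let $l=N^{-1/2}$ and let $p(i)$ be the nearest neighbour of $i$. Then
\[
r_i^{-a}\le l^{-a}+\dist(z_i,\partial)^{-a}+|z_i-z_{p(i)}|^{-a}1_{\{|z_i-z_{p(i)}|<l\}},
\]
with distances cut off at $\delta$. Expand the product and sum over $p$. The nearest-neighbour graph has no cycles other than $2$-cycles, so we can sum over the points starting from the leaves, with weight $\delta^2$ per point.

A point attached to a parent contributes at most $CNl^{2-a}=Cl^{-a}$, including the choice of parent. A $2$-cycle contributes at most $CNl^{2-2a}=Cl^{-2a}$. Any other point contributes at most $Cl^{-a}$, because $a<1$ and $\Omega$ is Lipschitz. If $l<\delta$ we simply use $r_i^{-a}\le l^{-a}$. In all cases the total is at most $(Cl^{-a})^N$.
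\end{proof}

\subsection{Convergence of the weight (proofs of Theorems \ref{T:SG} and \ref{T:univ})}

Fix a small $r>0$. Let $M_v=T^v_{r/\delta}O_v$ and
\[
X^r_\delta=t_\delta\sum_{\delta v\in\Omega_r}\rho(\delta v)M_v .
\]
We first show that
\begin{equation}\label{eq:L2}
\lim_{r\to0}\limsup_{\delta\to0}\mu_{D_\delta}[(X_\delta-X_\delta^r)^2]=0 .
\end{equation}
The vertices outside $\Omega_r$ contribute $o(1)$, by \eqref{eq:onsager} with $N=2$ and dominated convergence. Divide $\Omega_r$ into $O(r^{-2})$ pieces $S$ using a grid of mesh $r$, and set
\[
Y_S=t_\delta\sum_{\delta v\in S}\rho(\delta v)(O_v-M_v).
\]
By the Markov property, $Y_S$ and $Y_{S'}$ are orthogonal when $\dist(S,S')>3r$. By \eqref{eq:onsager}, the terms $O_v$ contribute $O(r^{2-a})$ to the $L^2$ norm of $Y_S$. The terms $M_v$ do the same. Indeed, both parts of Corollary \ref{C:mix} and \eqref{eq:potter} give
\[
\mu_{D_\delta}[M_v^2]\le C\|M_v\|_4^2\le C\,u(1/\delta)^2r^{-2a}.
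\]
So the total second moment is $O(r^{2-2a})$, which proves \eqref{eq:L2}.

Now keep $r$ fixed. By Proposition \ref{P:cos} and Corollary \ref{C:mix}(b), uniformly over $\delta v\in\Omega_r$,
\[
\frac{M_v}{u(1/\delta)}=r^{-x}\cos\big(\pi h_{r/\delta}(v)\big)+o(1)\qquad\text{in }L^1(\mu_{D_\delta}),
\]
where $h_{r/\delta}(v)$ is the circle average about $v$. Thus $X^r_\delta$ is asymptotically a Riemann sum of bounded functions of circle averages. By (G1), the moments of this sum converge, jointly with the characteristic function of $h$. Hence
\[
(h,X^r_\delta)\longrightarrow\Big(\phi,\int_{\Omega_r}\rho\,r^{-x}\cos(\pi\phi_r)\Big)\quad\text{in law}.
\]
Together with \eqref{eq:L2}, this gives $(h,X_\delta)\to(\phi,\cC(\rho))$. By Lemma \ref{L:mom}, for every bounded continuous function $\Phi$ of finitely many tested values of the field,
\[
\mu_{D_\delta}[\Phi(h)e^{X_\delta}]\longrightarrow\EE[\Phi(\phi)e^{\cC(\rho)}].
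\]
This proves Theorem \ref{T:SG}.

In this section we used only that $O_v$ is bounded, has bounded support and satisfies Proposition \ref{P:cos}. The same proof therefore applies to $F-\mu[F]$, with the factor $\ell(F)$. Subtracting $\mu[F]$ does not change the weighted law, and parity-preserving translations have density $1/2$. This proves Theorem \ref{T:univ}. \qed

\subsection{Free energy (proof of Theorem \ref{T:free})}

The free energy of the spin model does not depend on the boundary conditions. A unit translation exchanges even and odd domains and reverses $t$. So $f$ is even, and we take $t>0$.

By \eqref{eq:Opoly}, for small $t'$ the couplings $J,U$ are positive and have positive derivatives in $t'$. The mean of $O_v$ at staggering $t'$ is a constant plus a positive combination of spin correlations. By Griffiths' inequalities, this mean increases if we replace the domain by an even subdomain containing $v$. It decreases if we replace the domain by an odd one.

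Tile a large square by even squares of side $R$, or by odd ones, and integrate these inequalities over $t'\in[0,t]$. A fraction $O(1/R)$ of the vertices is left out. With $Q_R$ an even square of side $R$, we obtain
\[
\log\mu_{Q_R}[e^{-t\sum O_v}]-CtR\le R^2f(t)\le\log\mu_{Q_R}[e^{t\sum O_v}]+CtR .
\]
Take $R=KR(t)$ for a fixed $K$. Then $t\sim K^{2-x}t_{1/R}$, and $tR\to0$ because $x<1$. Let $\cC=\cC(1)$ in the unit square. Theorem \ref{T:SG} and Lemma \ref{L:mom} give
\[
\log\EE[e^{-K^{2-x}\cC}]\le\liminf_{t\to0}K^2R(t)^2f(t)\le\limsup_{t\to0}K^2R(t)^2f(t)\le\log\EE[e^{K^{2-x}\cC}].
\]
The right-hand side is finite. The left-hand side is positive for large $K$, provided that $\PP(\cC<0)>0$.

To see this, shift $\phi$ by a smooth compactly supported function $\psi$ that equals $1$ on most of the square. The shifted law is equivalent to the original one. Under it $\cC$ has mean $\int\cos(\pi\psi(z))\,\mathrm{CR}(z)^{-x}\,\mathrm dz$, where $\mathrm{CR}$ is the conformal radius, and this is negative. Hence $f(t)\asymp R(t)^{-2}$. Finally, $R(t)=t^{-1/(2-x)+o(1)}$ by regular variation. \qed

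\end{document}
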